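# Finitely generated fields and arithmetic: a short proof in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that every infinite finitely generated field $K$ has a definable finitely generated subring with fraction field $K$, is bi-interpretable with $\mathbb Z$, and is characterised among finitely generated fields by one sentence. Earlier proofs use higher-dimensional cohomological Hasse principles, and in characteristic two they are conditional on resolution of singularities. We replace these tools by Hensel's lemma and the norm principle for a quaternion algebra. The proof is unconditional in all characteristics.

## 1. Introduction

Throughout, *definable* means first-order definable in the language of rings, with parameters. The *dimension* of a finitely generated field is its transcendence degree over the prime field, plus one in characteristic zero.

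### Previous results

Pop [P1] asked whether a finitely generated field is determined, among such fields, by its first-order theory. Rumely [R] had settled the case of global fields. Poonen [Po] defined global subfields and algebraic dependence inside finitely generated fields. Scanlon [Sc] reduced the problem to defining valuations, and Pop [P2] solved it in dimension two.

Dittmann [Di, Theorem 1.1 and Corollary 1.2] proved that a finitely generated field $K$ of dimension at least two has a definable subring which is finitely generated over the prime field and has fraction field $K$. He deduced that $K$ is bi-interpretable with $\mathbb Z$ and is characterised by one sentence. Pop [P3] gave a separate approach in characteristic different from two. The two approaches were merged by Dittmann and Pop [DP], whose result is the best previous one known to me.

These proofs rest on the cohomological Hasse principles conjectured by Kato, in the cases proved by Jannsen [J], Kerz–Saito [KS] and others. In characteristic two and dimension greater than three, [Di] and [DP] assume resolution of singularities.

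### What is new

Let $K$ be an infinite finitely generated field. Since its prime field is perfect, we can write
$$K=k_0(t_1,\dots,t_n)(\theta),\tag{1}$$
where $k_0$ is $\mathbb Q$ or $\mathbb F_p(t_0)$, the elements $t_1,\dots,t_n$ are algebraically independent over $k_0$, and $\theta$ is separable algebraic over $k_0(t_1,\dots,t_n)$.

This presentation gives a bijection $\nu\colon\mathbb N\to K$ under which the field operations are computable. A subset of $K^m$ is *arithmetical* if its preimage under $\nu$ is definable in $(\mathbb N,+,\cdot)$.

**Theorem 1.** *Let $K$ be an infinite finitely generated field of any characteristic. Every arithmetical subset of $K^m$ is definable in $K$.*

**Corollary 2.** *For every such $K$ the following hold.*

1. *Every subring of $K$ that is finitely generated, as a ring or as an algebra over the prime field, is definable. In particular, $K$ has definable subrings of both kinds with fraction field $K$.*
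2. *$K$ is bi-interpretable with $\mathbb Z$.*
3. *There is a sentence $\varphi_K$ in the language of rings such that a finitely generated field satisfies $\varphi_K$ if and only if it is isomorphic to $K$.*

This contains the main theorem of [Di] and its corollary, and removes their hypothesis in characteristic two. Our formulas depend on the presentation (1). We do not address the additional uniformity statements in [Di] and [DP].

Like the earlier proofs, ours starts from the results of Rumely and Poonen on global subfields. From there it needs only textbook algebra and number theory. It uses no higher Hasse principle, Galois cohomology, Milnor conjecture, alterations or resolution of singularities. It also does not need the theorem of [AKNS] that infinite finitely generated domains are bi-interpretable with $\mathbb Z$.

### The idea

We climb the tower (1) one variable at a time, from a subfield $k$ to $k(t)$. Two observations make each step short.

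First, we need not define any valuation. It suffices to have one formula which, for suitable parameters in $k$, distinguishes a given polynomial $x\in k[t]$ from a given $y\ne x$ in $K$. The parameters may depend on $x$ and $y$ in any way.

Second, this freedom lets us do without a local–global principle. Our formula says that a quaternion norm form represents a parameter $b$. By Hensel's lemma, the form attached to $x$ becomes isotropic after a finite extension $k'/k$ lying inside a local field. We have no control over $k'$, but we are free to *choose $b$ to be a norm from $k'$*. The norm principle then gives a solution over $k(t)$ itself.

Recognising a function by its values is an idea from [Sc]. Testing for poles with quadratic forms or algebras, after scaling by a small constant, occurs in [KR], [Di] and [Da].

## 2. The starting point

Arithmetical sets are closed under first-order operations and include all definable sets. Finitely generated subrings and subfields of $K$, and finitely generated algebras over such subfields, are computably enumerable and hence arithmetical.

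An embedding between computably numbered finitely generated fields is computable, because it is determined by the images of finitely many generators. So the notion of an arithmetical set does not depend on $\nu$, and it is compatible with passing to infinite finitely generated subfields.

We use two published results.

**Fact A** (Rumely [R]). *Every arithmetical relation on a global field $L$ is definable in $L$.*

Rumely defines in $L$ a copy of $(\mathbb N,+,\cdot)$ and a Gödel function encoding finite sequences of elements of $L$. These define, by recursion, the evaluation of rational expressions in generators of $L$. Thus the numbering of $L$ is definable, which gives the form stated above.

**Fact B** (Poonen [Po, Theorem 1.4]). *The relative algebraic closure of $k_0$ in $K$ is definable in $K$.*

This is the case of one element (in characteristic zero) or two elements (in positive characteristic) of Poonen's definition of algebraic dependence.

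## 3. Three classical lemmas

The lemmas in this section are standard, and we include their proofs. The first is a weak form of Cassels's embedding theorem [C], stated for all characteristics.

**Lemma 3.** *Let $E$ be a finite separable extension of a rational function field $k_0(\tau_1,\dots,\tau_l)$, where $l\ge0$. Then $E$ embeds over $k_0$ into a nonarchimedean completion of $k_0$.*

*Proof.* After rescaling a primitive element, we may assume that its minimal polynomial is $g(\tau,Y)$, with $g\in k_0[T_1,\dots,T_l,Y]$ monic in $Y$. The discriminant is nonzero and $k_0$ is infinite, so $g(c,Y)$ is separable for some $c\in k_0^l$.

By Chebotarev's theorem, some finite place of $k_0$ splits completely in the splitting field of $g(c,Y)$. Let $\Omega$ be the completion at that place. Then $g(c,Y)$ has a simple root in $\Omega$. By Hensel's lemma, $g(c',Y)$ has a root in $\Omega$ for every $c'\in\Omega^l$ close to $c$.

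Balls in $\Omega$ are uncountable, so we can choose the coordinates of $c'$ algebraically independent over $k_0$. Send $\tau$ to $c'$ and the primitive element to a root of $g(c',Y)$. ∎

**Lemma 4.** *Let $k$ be a subfield of a nonarchimedean local field $\Omega$. Let $\Psi\colon\Omega^l\to\Omega^l$ be a polynomial map with coefficients in $k$, with $\Psi(0)=0$ and with invertible linear part. Then every point of $k^l$ sufficiently close to $0$ has a preimage whose coordinates generate a finite separable extension of $k$.*

*Proof.* The inverse function theorem over $\Omega$, that is, Hensel's lemma in several variables [Se, Part II, Chapter II], gives a preimage at which the Jacobian is invertible. Its $l$ coordinates satisfy $l$ polynomial equations over $k$ with invertible Jacobian. They are therefore separable algebraic over $k$ [L, Chapter VIII, Proposition 5.3]. ∎

Write
$$N_a(X,Y)=X^2+XY+aY^2,\qquad q_{a,z}=N_a(X_1,X_2)-zN_a(X_3,X_4).$$
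Suppose that $a,z$ lie in a field $F$ of any characteristic and that $(1-4a)z\ne0$. Then $q_{a,z}$ is the norm form of the quaternion algebra given by
$$\alpha^2=\alpha-a,\qquad \beta^2=z,\qquad \beta\alpha=(1-\alpha)\beta .$$
In particular, its polar form is nondegenerate, and its nonzero values form a subgroup of $F^\times$.

The next lemma is a case of the norm principle (see [GS, §2.6]). We give the classical proof by descent.

**Lemma 5.** *Let $q=q_{a,z}$ be as above, and let $\mu\in F[T]$ be monic and irreducible. If $q$ has a nontrivial zero over $F[T]/(\mu)$, then $q$ represents $\mu(u)$ over $F$ for every $u\in F$.*

*Proof.* A nondegenerate isotropic form represents every element, so assume that $q$ is anisotropic over $F$. Let $G$ be its group of nonzero values. We show that $\mu(u)\in G$ by induction on $\deg\mu$.

Lift the given zero to a vector $\xi\in F[T]^4$ whose entries have degree less than $\deg\mu$. Their greatest common divisor is prime to $\mu$, so after dividing by it we may assume that it is $1$. Factor
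$$q(\xi)=e\,\mu\,\mu_1\cdots\mu_j$$
with the $\mu_i$ monic and irreducible. By anisotropy, $e$ is the value of $q$ at the leading coefficient vector of $\xi$, so $e\in G$.

Since $\deg q(\xi)\le2\deg\mu-2$, each $\mu_i$ has smaller degree than $\mu$. The vector $\xi$ is a nontrivial zero of $q$ modulo $\mu_i$, so $\mu_i(u)\in G$ by induction. Finally $\xi(u)\ne0$, so $q(\xi(u))\in G$. Evaluating the factorisation at $u$ gives $\mu(u)\in G$. ∎

## 4. One formula separates polynomials from all other elements

Fix $1\le i\le n$ in (1), and put
$$k=k_0(t_1,\dots,t_{i-1}),\qquad t=t_i .$$
For $y\in K$ and $\mathbf v=(a,b,c,r,\varepsilon)\in k^5$, put
$$z(y)=N_a(y,1)+\varepsilon\,\frac{y-r}{t-c}.$$
Let $\Phi(y,\mathbf v)$ be the following formula, interpreted in $K$:
$$\exists X_1,X_2,X_3,X_4:\qquad N_a(X_1,X_2)-z(y)\,N_a(X_3,X_4)=b.\tag{2}$$

**Proposition 6.** *Let $x\in k[t]$ and $y\in K$ with $y\ne x$. There is $\mathbf v\in k^5$ such that $\Phi(x,\mathbf v)$ holds and $\Phi(y,\mathbf v)$ fails.*

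*Proof.* We choose the five parameters in turn.

**Step 1: choice of $c$ and $r$.** Let $E=k_0(t_j:1\le j\le n,\ j\ne i)$. Then $k\subseteq E$, and $K/E(t)$ is finite and separable. After rescaling $\theta$, its minimal polynomial is $f(t,Y)$, with $f\in E[T,Y]$ monic in $Y$.

For all but finitely many $c\in k$, the polynomial $f(c,Y)$ is separable. For such a $c$, let $E_c$ be obtained from $E$ by adjoining one of its roots. Hensel's lemma lifts this root to a root of $f(c+s,Y)$ in $E_c[[s]]$. This gives an $E$-embedding
$$K\hookrightarrow E_c((s)),\qquad t\mapsto c+s .$$
Different values of $c$ induce different places of the one-variable function field $K/E$. The nonzero function $y-x$ has only finitely many zeros and poles, and $k$ is infinite. So we can fix $c$ such that $y-x$ has order $0$ in $s$.

Put $r=x(c)\in k$. Since $x-r$ is divisible by $s$,
$$\operatorname{ord}_s(y-r)=0.\tag{3}$$

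By Lemma 3, we may regard $E_c$ as a subfield of a nonarchimedean completion $\Omega$ of $k_0$. Thus $K\subseteq\Omega((s))$, the field $k$ is dense in $\Omega$, and $t=c+s$ is transcendental over $\Omega$. Let $w$ be the normalised discrete valuation of $\Omega$.

**Step 2: choice of $a$.** On the finite residue field of $\Omega$, the map $T\mapsto T^2+T$ is not injective, and hence not surjective. So we can choose $a\in k$ with $w(a)\ge0$ such that $T^2+T+a$ has no root in the residue field. Then $1-4a\ne0$. The reduction of $N_a$ is anisotropic, so
$$w\bigl(N_a(X,Y)\bigr)=2\min\bigl(w(X),w(Y)\bigr)\qquad(X,Y\in\Omega).\tag{4}$$

**Step 3: $\Phi(y,\mathbf v)$ fails whenever $\varepsilon,b\in k^\times$ and $w(b)$ is odd.** By (3), $z(y)$ has order $-1$ in $s$.

Let $(X,Y)$ be a nonzero pair in $\Omega((s))^2$. Write it as $s^j(X_0,Y_0)$ plus higher terms, with $(X_0,Y_0)\in\Omega^2$ nonzero. By (4), the leading term of $N_a(X,Y)$ is $N_a(X_0,Y_0)s^{2j}$.

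Suppose that (2) has a solution. Its first summand is zero or has even order in $s$, and its second summand is zero or has odd order. Their leading terms therefore cannot cancel. Since $b$ is a nonzero constant, it must be the leading term of the first summand. Hence $b=N_a(X_0,Y_0)$ for some $X_0,Y_0\in\Omega$. By (4), $w(b)$ is even, a contradiction.

It remains to find $\varepsilon,b\in k^\times$, with $w(b)$ odd, such that $\Phi(x,\mathbf v)$ holds.

**Step 4: choice of $\varepsilon$.** We claim that there are $\varepsilon\in k^\times$, a finite separable extension $k'/k$ inside $\Omega$, and $U,V\in k'[t]$ such that
$$z(x)=N_a(x+U,\,1+V)\ne0.\tag{5}$$

If $x\in k$, then $z(x)=N_a(x,1)\neq0$, and we take $\varepsilon=1$, $k'=k$ and $U=V=0$.

Now let $d=\deg x\ge1$. Because $r=x(c)$, the quotient $h=(x-r)/(t-c)$ is a polynomial in $k[t]$ of degree $d-1$. Let $P_j$ be the space of polynomials in $\Omega[t]$ of degree less than $j$. Define $\Psi\colon P_d\times P_d\to P_{2d}$ by
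$$\begin{aligned}\Psi(U,V)&=N_a(x+U,1+V)-N_a(x,1)\\&=x\,(2U+V)+(U+2aV)+N_a(U,V).\end{aligned}$$
In the monomial bases, this is a polynomial map $\Omega^{2d}\to\Omega^{2d}$ with coefficients in $k$.

Suppose that its linear part $x(2U+V)+(U+2aV)$ vanishes at $(U,V)$. Since $\deg(U+2aV)<d=\deg x$, we get $2U+V=0$ and $U+2aV=0$. As $1-4a\neq0$, this forces $U=V=0$. So the linear part is invertible.

By Lemma 4, for sufficiently small $\varepsilon\in k^\times$ we can solve $\Psi(U,V)=\varepsilon h$ over a finite separable extension $k'\subseteq\Omega$ of $k$. This is the equality in (5). Also $z(x)\neq0$, since it has degree $2d$.

**Step 5: choice of $b$.** Write $k'=k(\gamma)$, and let $\mu\in k[T]$ be the minimal polynomial of $\gamma$. By separability, $\mu=(T-\gamma)\lambda$ in $\Omega[T]$ with $\lambda(\gamma)\ne0$. For $u\in k$ close to $\gamma$,
$$w(\mu(u))=w(u-\gamma)+w(\lambda(\gamma)).$$
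Since $k$ is dense in $\Omega$, the value $w(u-\gamma)$ can be any sufficiently large integer. Choose $u\in k$ so that $w(\mu(u))$ is an odd integer, and put $b=\mu(u)\in k^\times$.

The polynomial $\mu$ stays irreducible over $F=k(t)$, and $F[T]/(\mu)\cong k'(t)$. By (5), the form $q_{a,z(x)}$ has the nontrivial zero $(x+U,\,1+V,\,1,\,0)$ over this field. By Lemma 5, it represents $b$ over $k(t)\subseteq K$.

Thus $\Phi(x,\mathbf v)$ holds, while $\Phi(y,\mathbf v)$ fails by Step 3. ∎

## 5. Proof of the main results

*Proof of Theorem 1.* Call an arithmetical set $A\subseteq K$ *full* if, for every $m$, all arithmetical subsets of $A^m$ are definable in $K$. In particular, a full set is definable. We must show that $K$ is full. We use the following observation.

$(*)$ *If $A$ is full and $\rho$ is a definable map from a subset of $A^l$ onto $B\subseteq K$, then $B$ is full.*

Indeed, let $Z\subseteq B^m$ be arithmetical. Its coordinatewise preimage under $\rho$ is an arithmetical subset of $A^{lm}$, so it is definable. The set $Z$ is the image of this preimage, so it is definable too.

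Put $k_i=k_0(t_1,\dots,t_i)$. We prove by induction that each $k_i$ is full.

The relative algebraic closure of $k_0$ in $K$ is a global field. It is definable in $K$ by Fact B, and hence full by Fact A. So its subfield $k_0$ is full.

Suppose that $k=k_{i-1}$ is full, and put $t=t_i$. Both $k$ and $k[t]$ are infinite arithmetical sets. Listing each in the order given by $\nu$ yields a bijection $\rho\colon k\to k[t]$ with arithmetical graph. The set
$$S=\{(u,\mathbf v)\in k\times k^5:\ K\models\Phi(\rho(u),\mathbf v)\}$$
is an arithmetical subset of $k^6$. Since $k$ is full, $S$ is definable in $K$.

For $u\in k$ and $y\in K$ we have
$$y=\rho(u)\iff\forall\,\mathbf v\in k^5\ \bigl((u,\mathbf v)\in S\ \Rightarrow\ \Phi(y,\mathbf v)\bigr).$$
The forward implication holds by the definition of $S$. The converse is Proposition 6 with $x=\rho(u)$.

The right-hand side is a first-order condition on $(u,y)$, so $\rho$ is definable. By $(*)$, the ring $k[t]$ is full. Applying $(*)$ to division shows that $k_i=k(t)$ is full. This completes the induction.

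Finally, let $\delta=[K:k_n]$. The definable map
$$k_n^{\delta}\to K,\qquad (c_0,\dots,c_{\delta-1})\mapsto\sum_j c_j\theta^j$$
is surjective. So $K$ is full by $(*)$. ∎

*Proof of Corollary 2.*

(1) These subrings are arithmetical, so they are definable by Theorem 1. A finite set of field generators of $K$ generates subrings of both kinds with fraction field $K$.

(2) Compose $\nu$ with a computable bijection $\mathbb Z\to\mathbb N$, and transport the ring operations of $\mathbb Z$ to operations $\oplus,\otimes$ on $K$. The sets definable in $(K,\oplus,\otimes)$ are exactly the arithmetical sets. By Theorem 1, these are exactly the sets definable in the field $K$. So the field has the same definable sets as a copy of $\mathbb Z$ on the same underlying set, and it is therefore bi-interpretable with $\mathbb Z$.

(3) As in [Di] and [DP], we apply the following general fact [AKNS, Proposition 2.28]. If a finitely generated structure in a finite language is bi-interpretable with arithmetic, then one sentence characterises it up to isomorphism among finitely generated structures in that language.

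Add to the ring language a symbol for inversion, with $0^{-1}=0$. Finitely generated fields are then finitely generated structures, so this fact applies to $K$ by (2). Inversion is definable in all fields by a single formula, so the new symbol can be eliminated from the resulting sentence. ∎
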